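\documentclass[10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4,amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{art}[thm]{}
\newtheorem{cons}[thm]{Construction}
\numberwithin{equation}{subsection}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\an{{\rm an}}
\def\trop{{\rm trop}}
\newcommand{\Xan}{{X^{\rm an}}}
\newcommand{\Zan}{{Z^{\rm an}}}
\newcommand{\Hc}{{\mathscr H}}
\newcommand{\Ht}{\widetilde{\mathscr H}}
\newcommand{\Sc}{{\mathscr S}}
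\newcommand{\Pc}{{\mathscr P}}
\newcommand{\Vc}{{\mathscr V}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{A non-archimedean version of King's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the currents of integration of effective algebraic cycles on the Berkovich analytification of a projective variety. Consider a closed positive current of bidimension $(d,d)$ whose tropicalizations are tropical cycles with integer weights. Over an algebraically closed spherically complete field, we show that it is an algebraic cycle if and only if the finitely many atoms of one Monge--Amp\`ere measure have Abhyankar rank $d$. A variant holds without spherical completeness.

The main step applies to all closed positive currents: a single atom of divisorial type forces the current to contain a whole algebraic subvariety. As an application, convergence of effective cycles as currents can be tested on one Chambert-Loir measure.
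\bigskip

MSC: Primary 32U40; Secondary 14C25, 14G22, 14G40, 14T20, 32P05.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In complex geometry, subvarieties can be recognized by their currents of integration. King \cite{King} proved that a closed positive current which is locally rectifiable with integer multiplicities is an effective analytic cycle. Siu \cite{Siu} showed how to split off the analytic components of an arbitrary closed positive current. These theorems allow one to return to geometry after working with currents.

In non-archimedean Arakelov theory, currents on Berkovich spaces take over the role of models, and they are studied through their tropicalizations. Burgos Gil, Gubler and K\"unnemann \cite[Theorem 8.2.3]{BGK} proved that local heights of a projective variety for piecewise smooth metrics can be computed from the tropical cycles attached to its toric embeddings. From this point of view, an algebraic cycle is a compatible family of tropical cycles, and one wants to know which families occur. For a single tropical cycle, this is the realization problem. It contains the realizability of matroids \cite{KP}, and the Hodge index theorem gives further obstructions \cite{BH}. In this paper, we show that the problem for the whole family has a simple answer.

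\subsection{Integral currents on Berkovich spaces}

Let $K$ be an algebraically closed field which is complete for a non-trivial non-archimedean absolute value, and let $X\subset\P^N_K$ be a projective variety. Building on work of Lagerberg \cite{Lag}, Chambert-Loir and Ducros \cite{CLD} defined smooth $(p,q)$-forms and currents on $\Xan$. An effective cycle $Z$ of dimension $d\geq 1$ has a closed positive current of integration $\delta_Z$ of bidimension $(d,d)$.

A morphism $\psi$ from $X$ to a product of projective spaces induces an extended tropicalization $\psi_\trop\colon\Xan\to N_\Sigma$ to the corresponding tropical toric variety. We call a closed positive current $T$ \emph{integral} if $\psi_{\trop,*}(T)$ is given by an effective tropical cycle with integer weights for every such $\psi$. This is our substitute for rectifiability. The currents $\delta_Z$ are integral. By Jell's global tropicalization theorem \cite{Jell}, an integral current is determined by its family of tropical cycles.

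In contrast with the complex case, there are many integral currents which are not algebraic cycles. Some of them do not come from a cycle over any extension of $K$, see Example \ref{ex:vamos}.

\subsection{King's theorem}

Let $\varphi=\log\max_i|s_i|$ be the \emph{Fubini--Study metric} given by forms $s_i$ of the same degree without common zeros on $X$, for instance by the coordinates. A closed positive current $T$ of bidimension $(d,d)$ has a Monge--Amp\`ere measure
\[
\mu_T(\varphi)=c_1(\varphi)^d\wedge T
\]
on $\Xan$, see \S\ref{subsec:MA}. For $T=\delta_Z$, this is the Chambert-Loir measure of $Z$. We write $a(x)$ for the Abhyankar rank of $x\in\Xan$, recalled in \S\ref{subsec:notation}. By Ducros \cite[Theorem 3.4]{Duc}, it is the largest dimension of a tropicalization of the germ of $\Xan$ at $x$.

\begin{theointro}\label{intro:king}
Let $T$ be an integral current of bidimension $(d,d)$ on $\Xan$ and let $\varphi$ be a Fubini--Study metric. Then $\mu_T(\varphi)=\sum_{i=1}^l n_i\delta_{x_i}$ with positive integers $n_i$ and with $a(x_i)\geq d$. If $K$ is spherically complete, then the following are equivalent:
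\begin{enumerate}
\item $T=\delta_Z$ for an effective algebraic cycle $Z$ of dimension $d$ on $X$.
\item Every $x\in\supp(T)$ satisfies $a(x)\leq d$.
\item $a(x_i)=d$ for $i=1,\dots,l$.
\end{enumerate}
\end{theointro}

Thus realizability of the whole family is decided at finitely many points. This is proven in Theorem \ref{thm:king}, which also covers fields such as $\mathbb C_p$. There one has to add to (iii) that the $x_i$ are \emph{cartesian}, a condition which excludes the analogues of points of type $4$.

\subsection{Algebraic components of closed positive currents}

We say that $x\in\Xan$ has \emph{divisorial type $d$} if $x$ is cartesian, the completed residue field $\Hc(x)$ has the same value group as $K$, and its residue field is finitely generated of transcendence degree $d$. Such a point need not lie on a $d$-dimensional subvariety. For example, the Gauss point of a transcendental analytic disc in $\P^{2,\an}$ has divisorial type $1$ and is Zariski dense. The next result shows that such a transcendental point is never an atom of $\mu_T(\varphi)$. No integrality is assumed.

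\begin{theointro}\label{intro:atom}
Let $T$ be a closed positive current of bidimension $(d,d)$ on $\Xan$ and let $\varphi$ be a Fubini--Study metric. Suppose that $\mu_T(\varphi)$ has an atom at a point $x$ of divisorial type $d$. Then the Zariski closure $Z$ of $x$ has dimension $d$, and
\[
T=w\,\delta_Z+T'
\]
for a real number $w>0$ and a closed positive current $T'$ whose Monge--Amp\`ere measures put no mass on $\Zan$.
\end{theointro}

This is Theorem \ref{thm:atom}. In Theorem \ref{thm:convergence}, we deduce the following convergence criterion, which also gives convergence of differences of local heights.

\begin{theointro}\label{intro:conv}
Let $Z,Z_1,Z_2,\dots$ be effective real cycles of dimension $d$ on $X$. If the Chambert-Loir measures of the $Z_j$ converge weakly to that of $Z$ for one Fubini--Study metric, then $\delta_{Z_j}\to\delta_Z$ as currents.
\end{theointro}

To our knowledge, no version of King's theorem was known on Berkovich spaces. The closest result is Lagerberg's characterization of tropical hypersurfaces among closed positive $(1,1)$-currents on $\R^n$ \cite{Lag}. Recent work in non-archimedean pluripotential theory treats plurisubharmonic functions \cite{Wu} or Monge--Amp\`ere measures on a fixed balanced polyhedral space \cite{BMP}. In one respect our result falls short of King's: his theorem is local, whereas our proof uses projectivity. We make no claim about currents defined only on an open subset of $\Xan$.

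\subsection{Guideline to this paper}

In Section \ref{sec:currents}, we construct the measures $\mu_T$ by the method of Bedford and Taylor \cite{BT}, which was brought to Berkovich spaces in \cite[\S5.6]{CLD}. In Section \ref{sec:mult}, we read their masses at a point $x$ as a function of linear systems in the residue field at $x$. If $x$ has divisorial type $d$, then this function is a multiple of the intersection number.

Section \ref{sec:components} contains the main argument. We reduce the forms of degree $m$ at $x$. The resulting linear system has self-intersection $O(m^d)$ because the total Monge--Amp\`ere mass is $O(m^d)$. This bounds the Hilbert function of the Zariski closure of $x$. The count is in the spirit of Artin and Whaples \cite{AW} and uses Newton--Okounkov bodies \cite{KK,LM}. To split off $\delta_Z$, we adapt the proof of the Skoda--El Mir theorem \cite[III.2.3]{Dem} and prove a constancy theorem.

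In Section \ref{sec:king}, we use integration on tropical toric varieties \cite{BGK} to show that integrality forces the relevant residue fields to be finitely generated. Section \ref{sec:applications} contains the convergence criterion and examples showing that the hypotheses are needed.

\subsection{Notation and conventions}\label{subsec:notation}

We keep $K$, $X\subset\P^N_K$ and $d\geq1$ as above. The residue field $k$ of $K$ is algebraically closed, and $|K^\times|$ is divisible. Let $L=\mathcal O_X(1)$ and let $R=\bigoplus_m R_m$ be the homogeneous coordinate ring. Degrees of cycles are taken with respect to $L$.

For $x\in\Xan$, let $\Ht(x)$ be the residue field of $\Hc(x)$. The \emph{Abhyankar rank} is
\[
a(x)\coloneqq\trdeg(\Ht(x)/k)+\dim_\Q\bigl((|\Hc(x)^\times|/|K^\times|)\otimes\Q\bigr).
\]
The \emph{Zariski closure} of $x$ is the smallest closed subvariety $Y$ with $x\in Y^\an$. Then $K(Y)$ is dense in $\Hc(x)$, and $a(x)\leq\dim Y$ by Abhyankar's inequality. We call $x$ \emph{cartesian} if every finite dimensional $K$-subspace of $\Hc(x)$ has an orthogonal basis. This is automatic if $K$ is spherically complete \cite[\S2.4.4]{BGR}.

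For tropical toric varieties $N_\Sigma=\coprod_\sigma N(\sigma)$ and classical tropical cycles on them, we follow \cite[\S1 and Definition 5.1.1]{BGK}.

\section{Positive currents and Monge--Amp\`ere measures}\label{sec:currents}

In this section, we attach Monge--Amp\`ere measures to a closed positive current. We show that they are local and that their atoms satisfy a comparison principle.

\subsection{Forms and positive currents}

\begin{art}\label{charts}
A \emph{chart} consists of an open subset $W\subset\Xan$ and functions $f_i=s_i/s_0$ for $i=1,\dots,r$, where $s_0,\dots,s_r\in R_m$ have no zeros on the closure of $W$. We put $\xi_i=\log|f_i|$ and $\xi=(\xi_1,\dots,\xi_r)\colon W\to\R^r$. We use the following facts from \cite[\S3]{CLD}, see also \cite{Gub} and \cite[Remark 7.1.3]{BGK}.

Near any point, finitely many smooth forms can be written as pull-backs $\xi^*\alpha$ of Lagerberg forms in a common chart. If $\xi(W)$ lies in a finite union of affine subspaces with rational directions on which $\alpha$ restricts to zero, then $\xi^*\alpha=0$. Smooth partitions of unity exist, and smooth functions are dense in $C(\Xan)$. We denote by $J$ the involution of the algebra of forms which fixes functions and exchanges $d'\xi_i$ and $d''\xi_i$.
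\end{art}

\begin{lem}\label{lem:dimension}
Let $x$ be a point of a chart and let $e\geq0$. Suppose that for every $I\subset\{1,\dots,r\}$ with $|I|=e+1$, there is a polynomial $P=\sum_\alpha c_\alpha t^\alpha$ over $K$ with
\[
|P(f_I)(x)|<\max_\alpha|c_\alpha f_I^\alpha(x)|.
\]
Then $\xi$ maps a neighbourhood of $x$ into a finite union of affine subspaces of dimension at most $e$ with rational directions.
\end{lem}

\begin{proof}
The inequality persists near $x$, so the maximum is attained twice there. Hence $\xi_I$ takes its values in a finite union of affine hyperplanes of $\R^I$. Intersecting these conditions over all $I$ gives finitely many affine subspaces of $\R^r$. None of them projects onto any $\R^I$, so they have dimension at most $e$.
\end{proof}

For $(p,0)$-forms $\beta,\gamma$, we put $\langle\beta,\gamma\rangle\coloneqq(-1)^{p(p-1)/2}\beta\wedge J\gamma$. We call $\beta$ \emph{decomposable} if $\beta=b_1\wedge\dots\wedge b_p$ with $(1,0)$-forms $b_i$. Then $\langle\beta,\beta\rangle=\bigwedge_i(b_i\wedge Jb_i)$. By a partition of unity, every $(d,d)$-form is a finite sum of forms $\langle\beta,\gamma\rangle$ with $\beta,\gamma$ decomposable.

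\begin{definition}
A \emph{current of bidimension $(d,d)$} is a linear functional $T$ on $A^{d,d}(\Xan)$. It is \emph{closed} if it vanishes on the images of $d'$ and $d''$. It is \emph{positive} if the bilinear form $T(\langle\beta,\gamma\rangle)$ on $A^{d,0}(\Xan)$ is symmetric and positive semidefinite.

A $(1,1)$-form is \emph{symmetric} if it is locally of the form $\sum h_{ij}\,d'\xi_i\wedge d''\xi_j$ for a symmetric matrix $h$ of smooth functions. It is \emph{positive} if $h$ can be chosen positive semidefinite at every point.
\end{definition}

We need no continuity assumption on $T$. Positive currents in the sense of \cite[\S5.4]{CLD}, and in particular the currents $\delta_Z$ of effective cycles, are positive in this sense.

\begin{lem}\label{lem:positive}
Let $T$ be positive and let $\theta_1,\dots,\theta_d$ be positive $(1,1)$-forms.
\begin{enumerate}
\item $T(\chi\,\theta_1\wedge\dots\wedge\theta_d)\geq0$ for every smooth function $\chi\geq0$.
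\item The bilinear form $T(b\wedge Jb'\wedge\theta_2\wedge\dots\wedge\theta_d)$ in $b,b'\in A^{1,0}(\Xan)$ is symmetric and positive semidefinite.
\end{enumerate}
\end{lem}

\begin{proof}
Applying positivity to $\sqrt{\chi+\varepsilon}\,\beta$ and letting $\varepsilon\to0$ gives $T(\chi\langle\beta,\beta\rangle)\geq0$. For (i), we may assume that $\chi$ has compact support in a chart where each $\theta_i$ is given by a semidefinite matrix. After adding $\varepsilon$ times the identity, these matrices have smooth Cholesky factorizations. The product then becomes a sum of forms $\chi\langle\beta,\beta\rangle$. The value of $T$ is polynomial in $\varepsilon$, which proves (i).

In (ii), semidefiniteness follows from (i). The product $\theta_2\wedge\dots\wedge\theta_d$ is a combination of forms $\langle\beta',\beta'\rangle$ with smooth coefficients. Hence symmetry follows from $b\wedge Jb'\wedge\langle\beta',\beta'\rangle=\langle b\wedge\beta',b'\wedge\beta'\rangle$.
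\end{proof}

\subsection{Metrics}

We write metrics additively: for a metric $\varphi$ on $L^m$ and $s\in R_m$, the function $-\log\|s\|$ is denoted by $\varphi-\log|s|$. If $\varphi$ is smooth, then $c_1(\varphi)=d'd''(\varphi-\log|s|)$ on $\{s\neq0\}$. Let $\Sc_m$ be the set of smooth metrics on $L^m$ with $c_1(\varphi)$ positive, and let $\Pc_m$ be its closure under uniform convergence. A finite set $A\subset R_m$ without common zeros defines the Fubini--Study metric $\varphi_A=\log\max_{s\in A}|s|$.

\begin{art}\label{regmax}
Fix an even smooth probability density $\vartheta$ on $\R$ which is positive exactly on $(-1,1)$. We use the regularized maximum
\[
M_\varepsilon(t_1,\dots,t_r)\coloneqq\int_{\R^r}\max_i(t_i+\varepsilon y_i)\prod_i\vartheta(y_i)\,dy
\]
from \cite[I.5.18]{Dem}. It is smooth, convex and non-decreasing, commutes with adding a constant, and differs from the maximum by at most $\varepsilon$. An entry lying at least $2\varepsilon$ below the maximum may be omitted. It follows that $M_\varepsilon$, applied to elements of $\Sc_m$ and to terms $\log|s|$ with $s\in R_m$, gives an element of $\Sc_m$ provided that some entry is finite at each point.

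In particular, $\varphi_A\in\Pc_m$, and $\Pc_m$ is stable under maxima. It is also stable under convex combinations and under adding constants. We fix $\varphi_L\in\Sc_1$ and put $\omega=c_1(\varphi_L)$.

The function $h_B(t)\coloneqq M_B(t,0)$ satisfies $h_B''>0$ on $(-2B,2B)$ and
\begin{equation}\label{eq:average}
h_B(t)=\int_\R\max(t,c)\,h_B''(c)\,dc .
\end{equation}
Given a chart, choose $B$ with $|\xi_i|\leq B$ on $W$. For large $C$, the metric
\begin{equation}\label{eq:chartmetric}
M_B(\log|s_i|,\log|s_0|,m\varphi_L-C)\in\Sc_m
\end{equation}
equals $\log|s_0|+h_B(\xi_i)$ on $W$. Its first Chern form on $W$ is $h_B''(\xi_i)\,d'\xi_i\wedge d''\xi_i$.
\end{art}

From now on, $T$ is a closed positive current of bidimension $(d,d)$ on $\Xan$. Its \emph{degree} is $\deg(T)\coloneqq T(\omega^d)$. We have $\deg(\delta_Z)=\deg(Z)$ by \cite[Proposition 6.4.3]{CLD}. As $T$ is closed,
\begin{equation}\label{eq:mass}
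T\bigl(c_1(\varphi_1)\wedge\dots\wedge c_1(\varphi_d)\bigr)=m_1\cdots m_d\deg(T)\qquad(\varphi_i\in\Sc_{m_i}).
\end{equation}

\begin{lem}\label{lem:domination}
\leavevmode
\begin{enumerate}
\item For every symmetric $(1,1)$-form $\theta$, there are $m$ and $\varphi\in\Sc_m$ such that both forms $c_1(\varphi)\pm\theta$ are positive.
\item For every $(d,d)$-form $\alpha$, there is a constant $C_\alpha$, independent of $T$, with $|T(\alpha)|\leq C_\alpha\deg(T)$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover $\Xan$ by finitely many charts in which $\theta$ is given by a bounded symmetric matrix. A large multiple of the sum of all the metrics \eqref{eq:chartmetric} satisfies (i). For (ii), the Cauchy--Schwarz inequality reduces us to $\alpha=\bigwedge_i(b_i\wedge Jb_i)$. This case follows from (i), Lemma \ref{lem:positive} and \eqref{eq:mass}.
\end{proof}

\subsection{Monge--Amp\`ere measures}\label{subsec:MA}

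A \emph{potential} on an open subset $W\subset\Xan$ is a function $u=\varphi-\log|s|$, where $\varphi\in\Pc_m$ and where $s\in R_m$ has no zeros on $W$.

\begin{prop}\label{prop:MA}
For $\varphi_i\in\Pc_{m_i}$, there are unique positive Radon measures $\mu_T(\varphi_1,\dots,\varphi_d)$ on $\Xan$ which are weakly continuous under uniform convergence of the $\varphi_i$ and satisfy
\[
\int\chi\,d\mu_T(\varphi_1,\dots,\varphi_d)=T\bigl(\chi\,c_1(\varphi_1)\wedge\dots\wedge c_1(\varphi_d)\bigr)
\]
for smooth $\chi$ and $\varphi_i\in\Sc_{m_i}$. They have the following properties:
\begin{enumerate}
\item They are symmetric and have mass $m_1\cdots m_d\deg(T)$. In each variable, they are compatible with sums and convex combinations.
\item For fixed $\chi$, the continuity is uniform over all $T$ of bounded degree.
\item If $u_i=\varphi_i-\log|s_i|$ are potentials on $W$, then the restriction of the measure to $W$ depends only on $u_1,\dots,u_d$.
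\end{enumerate}
\end{prop}

We write $\mu_T(u_1,\dots,u_d)$ for the measure in (iii), and $\mu_T(\varphi)$ for $\mu_T(\varphi,\dots,\varphi)$.

\begin{proof}
For smooth metrics, the measures exist by Lemma \ref{lem:positive} and the Riesz representation theorem. Let $\chi$ be smooth with compact support in $W$ and put $\Theta=c_1(\varphi_2)\wedge\dots\wedge c_1(\varphi_d)$. Suppose that $c_1(\varphi_1)-c_1(\varphi_1')=d'd''v$ on $W$. Choose a smooth $\rho\colon\Xan\to[0,1]$ with support in $W$ which equals $1$ near $\supp(\chi)$. The identity
\[
\chi\,d'd''g-g\,d'd''\chi=d'(\chi\,d''g)+d''(g\,d'\chi)
\]
for $g=\rho v$ gives
\[
T\bigl(\chi\,(c_1(\varphi_1)-c_1(\varphi_1'))\wedge\Theta\bigr)=T(\rho v\,d'd''\chi\wedge\Theta).
\]
By Lemma \ref{lem:domination}, the form $d'd''\chi$ is a difference of first Chern forms of two elements of some $\Sc_m$. So the right-hand side has absolute value at most
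\[
2m\,m_2\cdots m_d\deg(T)\,\sup_W|v|.
\]
Taking $W=\Xan$ and changing one metric at a time, we get the continuous extension to the $\Pc_{m_i}$ together with (i) and (ii). If two metrics give the same potential on $W$, then the estimate applies to their smooth approximations with $\sup_W|v|\to0$. This proves (iii).
\end{proof}

In a chart, every function $\max_i(\xi_i+c_i)$ with $c_i\in\log|K^\times|$ is a potential of a Fubini--Study metric. Indeed, rescale the $s_i$ and add to them all monomials of degree $m$, multiplied by a sufficiently small constant. A potential $u_1=\log|f_1|$ gives the zero measure, since it comes from the same metric as the potential $0=0+0$.

\begin{lem}\label{lem:comparison}
Let $u,v,u_2,\dots,u_d$ be potentials near $x$ with $u\leq v$ and $u(x)=v(x)$. Then
\[
\mu_T(u,u_2,\dots,u_d)(\{x\})\leq\mu_T(v,u_2,\dots,u_d)(\{x\}).
\]
\end{lem}

\begin{proof}
Write $u=\varphi-\log|s|$ and $v=\varphi'-\log|s'|$. Add to $\varphi$ and $\varphi'$ Fubini--Study metrics which agree near $x$ with $\log|s'|$ and $\log|s|$, respectively. In this way, we may assume $s=s'$. For $\varepsilon>0$, the metric $\max(\varphi+\varepsilon,\varphi')$ agrees with $\varphi+\varepsilon$ near $x$. Hence it gives the same mass at $x$ as $u$. As $\varepsilon\to0$, it converges uniformly to $\max(\varphi,\varphi')$, which agrees with $\varphi'$ near $x$. The claim follows because the mass of the closed set $\{x\}$ is upper semicontinuous under weak convergence.
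\end{proof}

\section{The multiplicity of a current at a point}\label{sec:mult}

We express the atoms of the Monge--Amp\`ere measures at $x$ in terms of the residue field $\Ht(x)$. For a field extension $E/k$, let $\Vc(E)$ be the set of non-zero finite dimensional $k$-subspaces of $E$. The product $VV'$ of two subspaces is the span of the products of their elements.

\subsection{Linear systems in the residue field}

\begin{cons}\label{cons:Ix}
Let $x\in\Xan$ and $V\in\Vc(\Ht(x))$. Choose finitely many non-zero elements spanning $V$. Lift them to rational functions $f_j$ on $X$ which are regular at $x$ and satisfy $|f_j(x)|=1$. Then $u_V\coloneqq\log\max_j|f_j|$ is a potential near $x$ with $u_V(x)=0$.

If $f$ lifts a non-zero element of $V$, then $|(f-\sum c_jf_j)(x)|<1$ for some $c_j\in K$ with $|c_j|\leq1$. Hence $\log|f|\leq u_V$ near $x$. It follows that the germ of $u_V$ depends only on $V$, and that $u_V\leq u_{V'}$ near $x$ if $V\subset V'$. We define
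\[
I_x(V_1,\dots,V_d)\coloneqq\mu_T(u_{V_1},\dots,u_{V_d})(\{x\}).
\]

Given a Fubini--Study metric $\varphi_A$, choose $s_0\in A$ of maximal absolute value at $x$. Let $V(A,x)$ be spanned by the residue classes of the $s/s_0$ with $s\in A$. Then $\varphi_A-\log|s_0|=u_{V(A,x)}$ near $x$, and so
\begin{equation}\label{eq:atom}
\mu_T(\varphi_{A_1},\dots,\varphi_{A_d})(\{x\})=I_x\bigl(V(A_1,x),\dots,V(A_d,x)\bigr).
\end{equation}
\end{cons}

\begin{lem}\label{lem:vanishing}
If $V_1,\dots,V_d$ lie in a subfield of $\Ht(x)$ of transcendence degree less than $d$ over $k$, then $\mu_T(u_{V_1},\dots,u_{V_d})$ vanishes in a neighbourhood of $x$.
\end{lem}

\begin{proof}
Consider the chart formed by all the lifts $f_j$. Any $d$ of their residue classes satisfy a polynomial relation over $k$. Lifting it, we may apply Lemma \ref{lem:dimension} with $e=d-1$. So there is a neighbourhood of $x$ on which the pull-back of every Lagerberg $(d,d)$-form vanishes. Now approximate the $u_{V_i}$ by regularized maxima and use Proposition \ref{prop:MA}.
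\end{proof}

\begin{definition}\label{def:index}
An \emph{index} on $E$ is a symmetric function $I\colon\Vc(E)^d\to\R_{\geq0}$ with the following properties:
\begin{enumerate}
\item $I(VV',V_2,\dots,V_d)=I(V,V_2,\dots,V_d)+I(V',V_2,\dots,V_d)$.
\item $I(V,V_2,\dots,V_d)\leq I(V',V_2,\dots,V_d)$ if $V\subset V'$.
\item $I(V_1,\dots,V_d)=0$ if $\dim V_1=1$.
\item $I(V_1,\dots,V_d)=0$ if all $V_i$ lie in a subfield of transcendence degree less than $d$.
\end{enumerate}
\end{definition}

By \S\ref{subsec:MA} and Lemma \ref{lem:vanishing}, the function $I_x$ is an index on $\Ht(x)$.

\subsection{A characterization of the intersection number}

Let $E/k$ be finitely generated of transcendence degree $d$. A \emph{model} is a normal projective variety $M$ over $k$ with function field $E$. Given $V\in\Vc(E)$, the $\mathcal O_M$-submodule of $E$ generated by $V$ is invertible on all sufficiently high models. It is a globally generated line bundle $D_V$. We write $\Pic(M)$ additively and put
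\[
(V_1\cdots V_d)_E\coloneqq D_{V_1}\cdots D_{V_d}\in\Z .
\]
This is an index on $E$. For $k=\mathbb C$, it is the intersection index used by Kaveh and Khovanskii \cite{KK}.

\begin{prop}\label{prop:unique}
For every index $I$ on $E$, there is a unique $w\geq0$ such that $I(V_1,\dots,V_d)=w\,(V_1\cdots V_d)_E$ for all $V_i$. If $I$ has integer values, then $w\in\Z$.
\end{prop}

\begin{proof}
We first extend $I$ to line bundles. Let $D\subset E$ be a globally generated line bundle on a model $M$ and let $V\subset H^0(D)$ generate $D$. The section ring of $D$ is a finite module over the symmetric algebra of $V$. Hence
\[
H^0(D)\,H^0(jD)\subset H^0((j+1)D)=V\,H^0(jD)
\]
for $j\gg0$. By (i) and (ii) of Definition \ref{def:index}, we may replace $V$ by $H^0(D)$ without changing $I$. By (iii), the embedding $D\subset E$ is irrelevant. Thus $I$ extends to a symmetric multilinear form on $\varinjlim_M\Pic(M)$. For an effective Cartier divisor $G$, we have
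\begin{equation}\label{eq:effective}
I(G,V_2,\dots,V_d)\geq0,
\end{equation}
as we see from $H^0(D)\subset H^0(D+G)$ with $D$ sufficiently ample.

Next, we treat the case where $d-1$ of the subspaces are \emph{pencils}, i.e.\ have dimension $2$. After scaling, they are $P_i=k+kf_i$ for $i=1,\dots,d-1$. Every subspace is contained, up to scaling, in a product of pencils. So if the $f_i$ are algebraically dependent, then every index vanishes on $(P_1,\dots,P_{d-1},V)$ for all $V$.

Suppose that the $f_i$ are algebraically independent, and let $M$ be a model on which they define a morphism $g\colon M\to(\P^1)^{d-1}$. The linear form $\lambda(D)=I(P_1,\dots,P_{d-1},D)$ vanishes on pull-backs under $g$ by (iv). If $D$ has positive degree on the generic fibre of $g$, then some positive multiple of $D$ has a non-zero section there. This multiple becomes effective after adding the pull-back of an ample line bundle. By \eqref{eq:effective}, we get $\lambda(D)\geq0$. Therefore $\lambda$ is a non-negative multiple of the degree on the generic fibre, that is,
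\[
I(P_1,\dots,P_{d-1},V)=w(f_1,\dots,f_{d-1})\,(P_1\cdots P_{d-1}V)_E .
\]
Taking for $V$ a further pencil and using symmetry, we see that $w$ has the same value on all subsets of cardinality $d-1$ of a transcendence basis. Any two transcendence bases are joined by a chain of exchanges of one element. So $w$ is constant.

We now prove the formula by induction on the number of subspaces which are not pencils. Fix $V_2,\dots,V_d$ and suppose that
\[
\Delta(D)\coloneqq I(D,V_2,\dots,V_d)-w\,D\cdot D_{V_2}\cdots D_{V_d}
\]
vanishes on all pencils. We have to show that $\Delta(D_V)=0$ whenever $\dim V\geq3$. Let $M$ be a model on which $D_V$ and all $D_{V_i}$ are defined. Choose general $v_1,\dots,v_r\in V$ and let $G_1,\dots,G_r\in|D_V|$ be their divisors. As $V$ is base point free, any $j$ of the $G_a$ meet in codimension at least $j$.

Pass to a higher model on which the line bundles of all pencils $P_{ab}=kv_a+kv_b$ are defined. There $D_V-D_{P_{ab}}$ is the class of the effective Cartier divisor $F_{ab}$ whose order along each prime divisor is the minimum of the orders of $G_a$ and $G_b$. The image of $F_{ab}$ in $M$ has codimension at least $2$, so $F_{ab}\cdot D_{V_2}\cdots D_{V_d}=0$. Hence
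\[
\Delta(D_V)=\Delta(F_{ab})=I(F_{ab},V_2,\dots,V_d)\geq0
\]
for all $a<b$. At most $d$ of the $G_a$ have non-zero order along a given prime divisor. Therefore $d\sum_aG_a-\sum_{a<b}F_{ab}$ is effective, and \eqref{eq:effective} gives
\[
\binom r2\,\Delta(D_V)\leq d\,r\,I(V,V_2,\dots,V_d).
\]
Letting $r\to\infty$ shows $\Delta(D_V)=0$.

Finally, let $V$ be a very ample linear system on a model and let $V'\subset V$ consist of the sections vanishing at a smooth closed point. Then $(V\cdots V)_E-(V'\cdots V')_E=1$. So $w=I(V,\dots,V)-I(V',\dots,V')$, which proves uniqueness and the last claim.
\end{proof}

\begin{definition}
Let $x$ have divisorial type $d$. The \emph{multiplicity} $w_T(x)$ of $T$ at $x$ is the constant which Proposition \ref{prop:unique} attaches to the index $I_x$ on $\Ht(x)$.
\end{definition}

\section{Algebraic components of closed positive currents}\label{sec:components}

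The goal of this section is to prove Theorem \ref{intro:atom}. We first find the subvariety $Z$, then restrict $T$ to $\Zan$, and finally identify the restriction.

\subsection{The Zariski closure of an atom}

\begin{thm}\label{thm:closure}
Let $x$ have divisorial type $d$ and suppose that $w_T(x)>0$. Then the Zariski closure $Y$ of $x$ has dimension $d$, and
\[
w_T(x)\deg(Y)\leq\deg(T).
\]
\end{thm}

\begin{proof}
Put $E=\Ht(x)$ and choose $s_0\in R_1$ with $s_0(x)\neq0$. Let $H_m$ be the image of $s_0^{-m}R_m$ in $K(Y)\subset\Hc(x)$, so that $\dim_KH_m$ is the Hilbert function of $Y$. Let $V_m\subset E$ be the reduction of the unit ball of $H_m$. Since $x$ is cartesian and $|\Hc(x)^\times|=|K^\times|$, the space $H_m$ has an orthonormal basis. It reduces to a basis of $V_m$, and hence
\begin{equation}\label{eq:dim}
\dim_kV_m=\dim_KH_m .
\end{equation}
We have $1\in V_1$ and $V_mV_{m'}\subset V_{m+m'}$, and $E$ is the fraction field of $\bigcup_mV_m$.

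The orthonormal basis lifts to $s_0^{-m}R_m$. Therefore $u_{V_m}$ is a potential of a Fubini--Study metric on $L^m$. Bounding the atom at $x$ by the total mass, we obtain
\begin{equation}\label{eq:bezout}
w_T(x)\,(V_m\cdots V_m)_E\leq m^d\deg(T).
\end{equation}

It remains to bound $\dim V_m$ by the self-intersection. Let $z_1,\dots,z_d$ be parameters at a smooth closed point of a model of $E$. Let $\nu\colon E^\times\to\Z^d$ be the associated lexicographic valuation. Its residue field is $k$, so the set $\Gamma_m=\nu(V_m\setminus\{0\})$ has exactly $\dim V_m$ elements. Let $Q_m$ be its convex hull.

There are $m_0$ and $g\in E^\times$ with $g,gz_1,\dots,gz_d\in V_{m_0}$. For $m\geq m_0$, the differences of elements of $\Gamma_m$ thus generate $\Z^d$. Moreover, $Q_m$ contains a translate of $\lfloor m/m_0\rfloor$ times the standard simplex, and hence a cube with side $\ell_m=\lfloor m/m_0\rfloor/d$. A translate of $[0,1]^d$ is then contained in $\ell_m^{-1}Q_m$, and convexity gives
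\begin{equation}\label{eq:lattice}
\dim V_m=\#\Gamma_m\leq\vol\bigl(Q_m+[0,1]^d\bigr)\leq(1+\ell_m^{-1})^d\vol(Q_m).
\end{equation}
By Khovanskii's theorem \cite{Kho}, the $j$-fold sum $\Gamma_m+\dots+\Gamma_m$ has $\vol(Q_m)j^d+o(j^d)$ elements. This number is at most $h^0(jD_{V_m})$. Asymptotic Riemann--Roch for the globally generated line bundle $D_{V_m}$ yields
\begin{equation}\label{eq:okounkov}
d!\,\vol(Q_m)\leq(V_m\cdots V_m)_E .
\end{equation}
Combining \eqref{eq:dim}--\eqref{eq:okounkov}, we get
\[
w_T(x)\dim_KH_m\leq(1+o(1))\deg(T)\,\frac{m^d}{d!}.
\]
Hence $\dim Y\leq d$. Equality holds since $a(x)=d$. Comparing leading coefficients proves the inequality.
\end{proof}

The next lemma allows us to apply this inequality at other points of $Y^\an$.

\begin{lem}\label{lem:divisorial}
Let $Z\subset X$ be a closed subvariety of dimension $d$ and let $y\in\Zan$ satisfy $\trdeg(\Ht(y)/k)=d$. Then $y$ has divisorial type $d$ and Zariski closure $Z$.
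\end{lem}

\begin{proof}
The Zariski closure is $Z$ by Abhyankar's inequality. Lifting a transcendence basis, we see that $\Hc(y)$ is a finite extension of the completion $F$ of $K(t_1,\dots,t_d)$ for the Gauss norm. This gives the conditions on the value group and on the residue field.

The field $F$ is stable by the theorem of Grauert and Remmert \cite[\S5.3.2]{BGR}. So $\Hc(y)$ has an orthonormal $F$-basis $e_1,\dots,e_n$. A finite dimensional $K$-subspace of $\Hc(y)$ is isometric to a nearby subspace of $\bigoplus_iK(t)e_i$. After clearing denominators, the latter lies in the span of finitely many of the orthonormal elements $t^\alpha e_i$. It therefore has an orthogonal basis \cite[\S2.4.1]{BGR}.
\end{proof}

\subsection{Restriction to a subvariety}

\begin{prop}\label{prop:restriction}
Let $Z\subset X$ be a closed subvariety. Then $T=S+T'$ with closed positive currents $S$ and $T'$ such that $S$ is supported in $\Zan$ and
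\[
\mu_{T'}(\varphi_1,\dots,\varphi_d)(\Zan)=0\qquad\text{for all }\varphi_i\in\Pc_{m_i}.
\]
\end{prop}

\begin{proof}
We may assume $Z\neq X$. Let $Z$ be the common zero set of $s_1,\dots,s_l\in R_m$ and put $u=M_1(\log|s_1|,\dots,\log|s_l|)-m\varphi_L$. Off $\Zan$, the function $u$ is smooth and $m\omega+d'd''u$ is positive. It tends to $-\infty$ along $\Zan$. Choose a smooth non-increasing $\rho\colon\R\to[0,1]$ which is $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. The functions $\rho_r=\rho(u/r)$ are smooth on $\Xan$ and decrease to the characteristic function of $\Zan$ as $r\to\infty$.

Let $\Theta=c_1(\varphi_2)\wedge\dots\wedge c_1(\varphi_d)$ with $\varphi_i\in\Sc_{m_i}$, and let $c=\int\rho'(t)^2dt$. We claim that
\begin{equation}\label{eq:cutoff}
T(d'\rho_r\wedge d''\rho_r\wedge\Theta)\leq\frac cr\,m\,m_2\cdots m_d\deg(T).
\end{equation}
Let $h$ be the smooth function which vanishes near $-\infty$ and satisfies $h''(t)=\rho'(t/r)^2/(cr)$. Then $0\leq h'\leq1$, and
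\[
m\omega+d'd''h(u)-\frac rc\,d'\rho_r\wedge d''\rho_r=(1-h'(u))\,m\omega+h'(u)\,(m\omega+d'd''u)
\]
is positive. Now \eqref{eq:cutoff} follows from Lemma \ref{lem:positive} and \eqref{eq:mass}.

We define $S(\alpha)=\lim_{r\to\infty}T(\rho_r\alpha)$. The limit exists for $\alpha=\langle\beta,\beta\rangle$ by monotonicity, and in general by polarization. Both $S$ and $T'=T-S$ are positive, and $S$ is supported in $\Zan$.

A form of bidegree $(d-1,d)$ is a sum of forms $\eta=\beta\wedge J\gamma$ with $\beta$ decomposable. We have $T(\rho_r\,d'\eta)=-T(d'\rho_r\wedge\eta)$ and
\[
|T(d'\rho_r\wedge\eta)|^2\leq T\bigl(d'\rho_r\wedge d''\rho_r\wedge\langle\beta,\beta\rangle\bigr)\,T(\langle\gamma,\gamma\rangle).
\]
This is $O(1/r)$ by Lemma \ref{lem:domination}(i) and \eqref{eq:cutoff}. So $S(d'\eta)=0$. The same argument applies to $d''$. Hence $S$ and $T'$ are closed.

For the last claim, let $\varphi_1\in\Sc_{m_1}$ and $v=\varphi_1-m_1\varphi_L$. Then
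\[
T'(d'v\wedge d''v\wedge\Theta)=-T'(v\,d'd''v\wedge\Theta)\leq2\sup|v|\,m_1\cdots m_d\deg(T').
\]
By Lemma \ref{lem:positive}(ii) and by \eqref{eq:cutoff} for $T'$, we deduce
\[
|T'(\rho_r\,d'd''v\wedge\Theta)|=|T'(d'\rho_r\wedge d''v\wedge\Theta)|\leq C\,(\sup|v|/r)^{1/2}
\]
with $C$ independent of $r$ and of the metrics. Replacing each $\varphi_i$ in turn by $m_i\varphi_L$ gives
\[
\int\rho_r\,d\mu_{T'}(\varphi_1,\dots,\varphi_d)\leq m_1\cdots m_d\,T'(\rho_r\omega^d)+\frac{C'}{\sqrt r}\sum_i\sup|\varphi_i-m_i\varphi_L|^{1/2}.
\]
By continuity, this holds for all $\varphi_i\in\Pc_{m_i}$. Since $T'(\rho_r\omega^d)=T(\rho_r\omega^d)-S(\omega^d)$, the right-hand side tends to $0$.
\end{proof}

\subsection{The constancy theorem}

\begin{thm}\label{thm:constancy}
Let $Z\subset X$ be a closed subvariety of dimension $d$. Let $S$ be a closed positive current of bidimension $(d,d)$ supported in $\Zan$, and put $w=\deg(S)/\deg(Z)$. Then $S=w\,\delta_Z$, and $w_S(y)=w$ for every $y\in\Zan$ of divisorial type $d$.
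\end{thm}

\begin{proof}
We start with the multiplicities. By Lemma \ref{lem:divisorial} and Theorem \ref{thm:closure}, we have $w_S(y)\leq w$ for all $y$ as in the statement. Fix such a point. Choose $s_0,\dots,s_d\in R_m$ of the same non-zero absolute value at $y$ such that the residue classes of the $s_i/s_0$ for $i\geq1$ are algebraically independent. The tuples without common zeros on $Z$ form a non-empty Zariski open subset of $R_m^{d+1}$. After a small perturbation, the $s_i$ therefore define a finite morphism $g\colon Z\to\P^d$ of degree $m^d\deg(Z)$.

Let $A$ consist of the $s_i$ and of multiples of all monomials of degree $m$, so small that they are strictly less than $\max_i|s_i|$ on $\Zan$. By Lemma \ref{lem:vanishing}, the measure $\mu_S(\varphi_A)$ is supported on the points $y=y_1,\dots,y_l$ of $\Zan$ lying over the Gauss point. Let $n_j\geq1$ be the residue degree of $g$ at $y_j$. It is the self-intersection of $V(A,y_j)$. By \eqref{eq:atom} and the fundamental inequality of valuation theory,
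\[
m^d\deg(S)=\sum_jw_S(y_j)\,n_j\leq w\sum_jn_j\leq w\,m^d\deg(Z)=m^d\deg(S).
\]
Hence $w_S(y)=w$. Applied to $\delta_Z$, this gives $w_{\delta_Z}(y)=1$.

Put $D=S-w\,\delta_Z$. Consider a chart $(W;f_1,\dots,f_d)$ and a smooth function $\chi$ with compact support in $W$. We claim that
\begin{equation}\label{eq:diagonal}
D\bigl(\chi\,d'\xi_1\wedge d''\xi_1\wedge\dots\wedge d'\xi_d\wedge d''\xi_d\bigr)=0.
\end{equation}
Let $u_i=\max(\xi_i,c_i)$ with $c_i\in\log|K^\times|$. By Lemma \ref{lem:vanishing}, the measures $\mu_S(u_1,\dots,u_d)$ and $\mu_{\delta_Z}(u_1,\dots,u_d)$ on $W$ are supported on the finitely many points of $\Zan$ which $(f_1,\dots,f_d)$ maps to the Gauss point with radii $e^{c_i}$. These have divisorial type $d$, so the first part gives
\[
\mu_S(u_1,\dots,u_d)=w\,\mu_{\delta_Z}(u_1,\dots,u_d).
\]
For $c_i$ in a bounded set and $C$ large, $u_i$ is a potential of $\max(\log|s_i|,\log|s_0|+c_i,m\varphi_L-C)$, where now $f_i=s_i/s_0$. This metric depends continuously on $c_i$. The equality thus holds for all real $c_i$. By \eqref{eq:average} and Proposition \ref{prop:MA}, it also holds for the potentials $h_B(\xi_i)$ of the smooth metrics \eqref{eq:chartmetric}. As $h_B''(\xi_i)>0$ on $W$, this proves \eqref{eq:diagonal}.

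It remains to show that $D$ vanishes near any $z\in\Zan$. Consider a chart $(W;f_1,\dots,f_r)$ around $z$. Any $d+1$ of the $f_i$ satisfy a polynomial relation on $Z$. By Lemma \ref{lem:dimension}, we may shrink $W$ so that $\xi(W)$ lies in a finite union of affine subspaces of dimension at most $d$.

A constant Lagerberg $(d,d)$-form on $\R^r$ restricts to the $d$-dimensional subspaces through a quadratic form in their Pl\"ucker coordinates. The degree two part of the homogeneous coordinate ring of the Grassmannian is an irreducible representation of ${\rm GL}_r$. It is therefore spanned by the ${\rm GL}_r(\Q)$-orbit of the square of one Pl\"ucker coordinate. It follows that each $d'\xi_I\wedge d''\xi_{I'}$ with $|I|=|I'|=d$ agrees on $W$ with a linear combination of forms
\[
\bigwedge_{i=1}^d\bigl(d'\log|g_i|\wedge d''\log|g_i|\bigr),
\]
where the $g_i$ are Laurent monomials in $f_1,\dots,f_r$. Now \eqref{eq:diagonal} and a partition of unity give $D=0$.
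\end{proof}

\subsection{Splitting off algebraic components}

\begin{thm}\label{thm:atom}
Let $x$ have divisorial type $d$ and suppose that $\mu_T(\varphi_A)(\{x\})>0$ for some Fubini--Study metric $\varphi_A$. Then $w_T(x)>0$, the Zariski closure $Z$ of $x$ has dimension $d$, and $T'=T-w_T(x)\,\delta_Z$ is closed and positive. The Monge--Amp\`ere measures of $T'$ are the restrictions of those of $T$ to $\Xan\setminus\Zan$.
\end{thm}

\begin{proof}
We have $w_T(x)>0$ by \eqref{eq:atom}, and $\dim Z=d$ by Theorem \ref{thm:closure}. Write $T=S+T'$ as in Proposition \ref{prop:restriction}. The measures of $T'$ have no atom at $x$, so $w_S(x)=w_T(x)$. Theorem \ref{thm:constancy} gives $S=w_T(x)\,\delta_Z$.
\end{proof}

\begin{cor}\label{cor:atomic}
Suppose that $\mu_T(\varphi_A)$ is supported on finitely many points of divisorial type $d$. Then $T=\delta_Z$ for an effective real cycle $Z$. The components of $Z$ are the Zariski closures of the atoms, and the closure of an atom $x$ has coefficient $w_T(x)$. In particular, $T$ is determined by $\mu_T(\varphi_A)$.
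\end{cor}

\begin{proof}
We use induction on the number of atoms. If there is none, then $\deg(T)=0$ and hence $T=0$ by Lemma \ref{lem:domination}(ii). Otherwise, apply Theorem \ref{thm:atom} to one atom and the induction hypothesis to $T'$. An atom lying on the subvariety just removed has this subvariety as its Zariski closure, and the multiplicities at the other atoms are unchanged. Finally, \eqref{eq:atom} computes $w_T(x)$ from the mass of the atom.
\end{proof}

\section{Integral currents}\label{sec:king}

We now bring in the tropicalizations of $T$. A morphism $\psi$ from $X$ to a product of projective spaces induces $\psi_\trop\colon\Xan\to N_\Sigma$. Smooth forms on $N_\Sigma$ pull back to smooth forms on $\Xan$, and $\psi_{\trop,*}$ is the dual map on currents.

\subsection{Integrality of Monge--Amp\`ere measures}

\begin{definition}
The closed positive current $T$ is \emph{integral} if for every such $\psi$, we have $\psi_{\trop,*}(T)=\delta_C$ for an effective classical tropical cycle $C$ of dimension $d$ on $N_\Sigma$. Thus $C$ is a sum of closures of tropical cycles $C_\sigma$ in the strata $N(\sigma)$, all with non-negative integer weights.
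\end{definition}

For an effective algebraic cycle $Z$, the current $\delta_Z$ is integral, and $C$ is the tropicalization of $\psi_*(Z)$. See \cite[Example 7.2.5 and Proposition 7.2.6]{BGK}.

\begin{prop}\label{prop:integer}
If $T$ is integral, then $\mu=\mu_T(\varphi_{A_1},\dots,\varphi_{A_d})$ is a finite sum of Dirac measures with positive integer coefficients, for all Fubini--Study metrics $\varphi_{A_i}$.
\end{prop}

\begin{proof}
Let $A_0\subset R_m$ be a further finite set without common zeros. Let $\psi$ be the morphism to a product of $d+1$ projective spaces given by $A_0,\dots,A_d$. We first show that $\psi_{\trop,*}(\mu)$ is a finite integer combination of Dirac measures.

Regularize $\varphi_{A_i}$ by $M_{\varepsilon_i}$ with $\varepsilon_i\leq1$. Its first Chern form is then the pull-back of a smooth form $\theta_i$ on $N_\Sigma$. On a stratum $N(\sigma)$, we have $\theta_i=d'd''u_i^{\varepsilon_i}$. Here $u_i^{\varepsilon_i}$ converges uniformly to a convex piecewise linear function $u_i$ with integer slopes. By Proposition \ref{prop:MA}, the measure $\psi_{\trop,*}(\mu)$ is the limit of
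\[
\sum_\sigma\theta_1\wedge\dots\wedge\theta_d\wedge\delta_{C_\sigma},
\]
and we may let the $\varepsilon_i$ tend to $0$ one after the other.

Let $q\in N(\tau)$ be a point in the boundary of $N(\sigma)$. In a neighbourhood of $q$ which does not depend on the $\varepsilon_i$, the coordinates vanishing at $q$ can be omitted from the regularized maxima. There the $\theta_i$ are pull-backs along $N(\sigma)\to N(\tau)$. Every polyhedron of $C_\sigma$ with $q$ in its closure has image of dimension less than $d$ under this projection \cite[Lemma 2.1.1]{BGK}. So the summand for $\sigma$ vanishes near $q$. Its support thus lies in a fixed compact subset of $N(\sigma)$, and it suffices to test against smooth functions $\chi$ with compact support in $N(\sigma)$.

Put $\eta=\chi\,\theta_2\wedge\dots\wedge\theta_d$. As $\varepsilon_1\to0$, we have
\[
\int_{C_\sigma}\theta_1\wedge\eta=\int_{C_\sigma}u_1^{\varepsilon_1}\,d'd''\eta\longrightarrow\int_{C_\sigma}u_1\,d'd''\eta=\int_{C'}\eta
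\]
by the tropical Poincar\'e--Lelong formula \cite[Theorem 5.4.4]{BGK}. Up to sign, $C'$ is the corner locus of $u_1$ on $C_\sigma$, which is a tropical cycle with integer weights. After $d$ such steps, we arrive at a tropical cycle of dimension $0$. This proves the claim about $\psi_{\trop,*}(\mu)$.

Any finite subset of $\Xan$ is mapped injectively by $\psi_\trop$ for a suitable $A_0$. Hence $\supp(\mu)$ has at most $\mu(\Xan)$ points. Choosing $A_0$ to separate them shows that all masses are integers.
\end{proof}

\begin{prop}\label{prop:fg}
Let $T$ be integral and let $x$ be an atom of $\mu_T(\varphi_A)$ with $a(x)\leq d$. Then $|\Hc(x)^\times|=|K^\times|$, and $\Ht(x)$ is finitely generated of transcendence degree $d$ over $k$. The index $I_x$ is a positive integer multiple of the intersection number.
\end{prop}

\begin{proof}
Let $V=V(A,x)$ and $E_0=k(V)$. By Lemma \ref{lem:vanishing}, we have $\trdeg(E_0/k)\geq d$. So $a(x)\leq d$ shows that equality holds, that $\Ht(x)$ is algebraic over $E_0$, and that $|\Hc(x)^\times|/|K^\times|$ is torsion. As $|K^\times|$ is divisible, the value groups agree.

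Let $E\subset\Ht(x)$ be a finite extension of $E_0$. The restriction of $I_x$ is an index on $E$, with integer values by Proposition \ref{prop:integer}. By Proposition \ref{prop:unique}, there is an integer $w_E$ with
\[
0<\mu_T(\varphi_A)(\{x\})=w_E\,(V\cdots V)_E=w_E\,[E:E_0]\,(V\cdots V)_{E_0}.
\]
All three factors on the right are positive integers. Hence $[E:E_0]$ is bounded independently of $E$. So $\Ht(x)$ is finite over $E_0$, and we may take $E=\Ht(x)$.
\end{proof}

\subsection{King's theorem}

\begin{thm}\label{thm:king}
Let $T$ be an integral current of bidimension $(d,d)$ on $\Xan$ and let $\varphi_A$ be a Fubini--Study metric. Then $\mu_T(\varphi_A)=\sum_{i=1}^ln_i\delta_{x_i}$ with positive integers $n_i$ and with $a(x_i)\geq d$. The following are equivalent:
\begin{enumerate}
\item $T=\delta_Z$ for an effective algebraic cycle $Z$ of dimension $d$.
\item Every $x\in\supp(T)$ satisfies $a(x)\leq d$, and all $x_i$ are cartesian.
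\item All $x_i$ are cartesian and satisfy $a(x_i)=d$.
\end{enumerate}
\end{thm}

For spherically complete $K$, every point is cartesian, and we obtain Theorem \ref{intro:king}.

\begin{proof}
The first claim follows from Proposition \ref{prop:integer} and Lemma \ref{lem:vanishing}. If (i) holds, then $T$ is supported on the components of $Z$, where $a(x)\leq d$. The $x_i$ are cartesian by Lemmas \ref{lem:vanishing} and \ref{lem:divisorial}. This gives (ii). Since the $x_i$ lie in $\supp(T)$, condition (ii) implies (iii).

Assume (iii). By Proposition \ref{prop:fg}, every $x_i$ has divisorial type $d$, and $w_T(x_i)$ is a positive integer. Then (i) follows from Corollary \ref{cor:atomic}.
\end{proof}

\section{Convergence of cycles and examples}\label{sec:applications}

We prove Theorem \ref{intro:conv} in a stronger form, where the limit cycle is not given in advance. Then we discuss the hypotheses of our results. For a cycle $Z$, we write $\mu_Z$ for $\mu_{\delta_Z}$. For Fubini--Study metrics, these are the Chambert-Loir measures \cite[\S6.9]{CLD}.

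\subsection{Convergence of cycles and local heights}

\begin{art}\label{limits}
Let $(Z_j)$ be a sequence of effective real cycles of dimension $d$ and of bounded degree. By Lemma \ref{lem:domination}(ii), the sequence $\delta_{Z_j}(\alpha)$ is bounded for every $\alpha$. Its limit along a non-principal ultrafilter defines a closed positive current $T$. By Proposition \ref{prop:MA}(ii), the measure $\mu_T(\varphi_1,\dots,\varphi_d)$ is the weak limit of the $\mu_{Z_j}(\varphi_1,\dots,\varphi_d)$ along this ultrafilter, for all $\varphi_i\in\Pc_{m_i}$.
\end{art}

\begin{thm}\label{thm:convergence}
Let $(Z_j)$ be a sequence of effective real cycles of dimension $d$. Suppose that $\mu_{Z_j}(\varphi_A)$ converges weakly to a measure $\mu$ which is supported on finitely many points of divisorial type $d$. Then there is a unique effective real cycle $Z$ with $\mu_Z(\varphi_A)=\mu$. We have $\delta_{Z_j}(\alpha)\to\delta_Z(\alpha)$ for all $\alpha\in A^{d,d}(\Xan)$, and
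\[
\mu_{Z_j}(\varphi_1,\dots,\varphi_d)\longrightarrow\mu_Z(\varphi_1,\dots,\varphi_d)\qquad\text{for all }\varphi_i\in\Pc_{m_i}.
\]
\end{thm}

\begin{proof}
The degrees are bounded because the total masses converge. Every limit $T$ as in \ref{limits} satisfies $\mu_T(\varphi_A)=\mu$. By Corollary \ref{cor:atomic}, we have $T=\delta_Z$ for a cycle $Z$ which depends only on $\mu$. So the limit is the same for all ultrafilters, which proves convergence.
\end{proof}

By Lemmas \ref{lem:vanishing} and \ref{lem:divisorial}, the Chambert-Loir measure of a cycle satisfies the hypothesis on $\mu$. This gives Theorem \ref{intro:conv}.

\begin{rem}
By \cite[Proposition 8.2.2]{BGK}, changing one metric changes the local height of a cycle by the integral of a continuous function against a Monge--Amp\`ere measure. In the situation of Theorem \ref{thm:convergence}, the difference of the local heights of $Z_j$ for any two choices of smooth or Fubini--Study metrics in the $\Pc_{m_i}$ therefore converges to the corresponding difference for $Z$.
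\end{rem}

\subsection{Examples}

In the first two examples, $X=\P^2$ with affine coordinates $(z,y)$, and $\varphi$ is the Fubini--Study metric of the homogeneous coordinates.

\begin{ex}
Let $K'/K$ be a complete valued extension and let $c\in K'\setminus K$. Integration over the line $y=c$ in $\P^2_{K'}$ defines an integral current $T$ on $\Xan$. We have $\mu_T(\varphi)=\delta_x$, where $\Hc(x)$ is the completion of $K(c)(z)$ for the Gauss norm. The point $x$ is Zariski dense, so $T$ is not a cycle over $K$.

If $c$ defines a point of type $2$ or $3$ of the Berkovich line, then $a(x)=2$. If $c$ defines a point of type $4$, then $a(x)=1$, but $K+Kc$ has no orthogonal basis. So the condition on $a(x_i)$ and the cartesian condition in Theorem \ref{thm:king}(iii) are both needed.
\end{ex}

\begin{ex}
Let $q$ be a prime which is invertible in $k$, and let $c_i\in K^\times$ with $1>|c_1|>|c_2|>\cdots$ and $c_i\to0$. Let $Z_j$ be $q^{-j}$ times the push-forward of $\P^1$ under
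\[
t\longmapsto\Bigl(t^{q^j},\ \sum_{i\leq j}c_i\,t^{q^{j-i}}\Bigr).
\]
The metric $\varphi$ pulls back to $q^j\log\max(1,|t|)$. Hence $\mu_{Z_j}(\varphi)$ is the Dirac measure at the image $x_j$ of the Gauss point.

Let $F$ be the completion of $\bigcup_iK(z^{1/q^i})$ for the Gauss norm. The $x_j$ converge to the point $x$ defined by $(z,\sum_ic_iz^{1/q^i})\in F^2$. Hensel's lemma shows by induction on $i$ that $z^{1/q^i}\in\Hc(x)$, so $\Hc(x)=F$. Thus $x$ is cartesian with $a(x)=1$, but $\Ht(x)$ is not finitely generated. In particular, $x$ lies on no algebraic curve. A limit $T$ as in \ref{limits} has $\mu_T(\varphi)=\delta_x$. So finite generation cannot be dropped in Theorem \ref{intro:atom}, and integrality cannot be dropped in Theorem \ref{intro:king}.
\end{ex}

\begin{ex}\label{ex:vamos}
Let $F\subset\R^7$ be the Bergman fan of the V\'amos matroid, a tropical cycle of dimension $3$. Let $X$ be the permutohedral toric variety. Its fan contains a subdivision of $F$, so the closure of $F$ defines a closed $\delta$-form \cite[Example 4.2.3]{BGK}. The pull-back of this $\delta$-form to $\Xan$ defines a closed current $T$ of bidimension $(3,3)$.

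Given $\psi$, let $C$ be the tropicalization of the graph of $\psi$, with projections $p_1,p_2$. By \cite[Proposition 7.2.3 and Example 7.2.5]{BGK}, the current $\psi_{\trop,*}(T)$ is given by the effective tropical cycle $p_{2,*}(p_1^*F\cdot C)$. As every smooth form has a global tropicalization \cite{Jell}, the current $T$ is positive, and hence integral.

For the blow-down $\psi\colon X\to\P^7$, we recover $F$. A cycle in $\P^7$ with this tropicalization has degree one, so it is a linear space realizing the V\'amos matroid. This matroid is not realizable over any field. Hence $T$ does not come from an effective cycle over any extension of $K$.
\end{ex}

\end{document}
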